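# Gumbel fluctuations and one-ball localization among Poissonian obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** For branching Brownian motion among mild Poissonian obstacles in any dimension, we prove that the logarithm of the population fluctuates on the scale $t/(\log t)^{1+2/d}$, with a Gumbel limit. All but a vanishing fraction of the particles lie in one ball of radius of order $(\log t)^{1/d}$. We find the limit law of its position and the population profile inside it. The same results hold for one Brownian motion in a soft Poissonian potential. The proofs rest on a Poisson limit theorem for the lowest Dirichlet eigenvalues. That theorem also covers hard obstacles, and it confirms the order of the spectral gap predicted by Sznitman.

## 1. Introduction

### Models

Fix $d\ge1$ and $a,\nu>0$. Let $\Pi$ be a Poisson process of intensity $\nu$ on $\mathbb R^d$, with law $\mathbb P$. Put $K_b=\bigcup_{x\in\Pi}\bar B(x,b)$. We consider three potentials.

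* **(H)** Hard obstacles: $V=\infty$ on $K_a$, and $V=0$ elsewhere.
* **(M)** Mild obstacles: $V=\kappa 1_{K_a}$, with $\kappa>0$.
* **(S)** Soft obstacles: $V=\sum_{x\in\Pi}W(\cdot-x)$. Here $W\ge0$ is bounded, of bounded variation, supported in $\bar B(0,a)$, and bounded below by a positive constant near $0$.

Let $\lambda_1(U)\le\lambda_2(U)\le\cdots$ be the Dirichlet eigenvalues of $H=-\frac12\Delta+V$ in a bounded open set $U$, and write $\lambda=\lambda_1$. For a Brownian motion $X$, put
$$u_t(x)=\mathbf E_x\exp\Big(-\int_0^tV(X_r)\,dr\Big),\qquad u_t=u_t(0).$$
Let $Q_t$ be the path measure with density $u_t^{-1}\exp(-\int_0^tV(X_r)dr)$ with respect to $\mathbf P_0$.

Branching Brownian motion (BBM) among mild obstacles starts from one particle at $0$. Particles split in two at rate $\beta$ outside $K_a$ and at rate $\beta_1\in[0,\beta)$ inside. Let $N_t$ be the population and $\mathsf E^\omega$ the expectation in a fixed environment. Then $\mathsf E^\omega N_t=e^{\beta t}u_t$, in model (M) with $\kappa=\beta-\beta_1$.

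Let $v$ be the volume of the unit ball. Let $\mu$ be the principal Dirichlet eigenvalue of $-\frac12\Delta$ in that ball, and $\varphi\ge0$ its $L^2$-normalized eigenfunction, extended by zero. Define $\pi(dx)=\varphi(x)dx/\int\varphi$ and
$$R_t=\Big(\frac{d\log t}{\nu v}\Big)^{1/d},\qquad E_t=\frac{\mu}{R_t^2},\qquad \gamma_t=\frac{2E_t}{d^2\log t},\qquad s_t=t\gamma_t .$$
Thus $s_t$ is a constant multiple of $t/(\log t)^{1+2/d}$.

### Previous results

Engländer [En] proved a weak law of large numbers for $N_t$. Öz [Öz, Theorem 1] proved the strong law, including the case $\beta_1=0$: almost surely,
$$\log N_t=\beta t-(1+o(1))\,tE_t. \tag{1.1}$$
He remarked that a finer result, even for $\mathsf E^\omega N_t$, seems far from trivial.

For one particle, Sznitman [S97, S98] proved $\log u_t\sim-tE_t$, pinning near the minima of a random variational problem, and bounds on eigenvalue fluctuations. For random walk among hard Bernoulli obstacles, Ding and Xu [DX] proved localization in one ball, and Ding, Fukushima, Sun and Xu [DFSX] found the profile inside it. For $d\ge2$, these works give no limit law for the survival probability or for the position of the ball.

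For (H) with $d\ge2$, Sznitman [S23] proved that the spectral gap in $(-L,L)^d$ is typically at least of order $(\log L)^{-1-2/d}$. He predicted that this is the true order.

Limit laws of the kind proved below are known for certain unbounded lattice potentials. See [BK, BKS] for doubly exponential tails, and [OR] for localization of a branching walk with Pareto rates.

### New results

In (M) and (S), let $\alpha$ be the quenched Lyapunov norm, recalled in (5.1). In (M) it is a multiple of the Euclidean norm. Put $I=\int e^{-\alpha(z)}dz$. Let $G$ and $Z$ be independent, with
$$P(G\le x)=\exp(-Ie^{-x}),\qquad P(Z\in dz)=I^{-1}e^{-\alpha(z)}dz .$$
For each model we define a deterministic centering
$$\bar E_t=E_t\big(1+O((\log t)^{-1/(6d)})\big).$$
In (M) and (S) we also define a point $Z_t$ that depends only on the environment.

**Theorem 1 (BBM).** *Under the joint law of the environment and the BBM, as $t\to\infty$,*
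$$\Big(\frac{\log N_t-(\beta-\bar E_t)t}{s_t},\ \frac{Z_t}{s_t}\Big)\Rightarrow(G,Z),$$
*and $(\log N_t-\log\mathsf E^\omega N_t)/s_t\to0$ in probability. For every Borel set $\Gamma\subset\mathbb R^d$,*
$$\frac{\#\{\text{particles in }Z_t+R_t\Gamma\text{ at time }t\}}{N_t}\longrightarrow\pi(\Gamma)\quad\text{in probability}.$$
*In particular, the fraction of the population in $B(Z_t,R_t)$ tends to one.*

**Theorem 2 (one particle).** *In (M) and (S),*
$$\Big(\frac{\log u_t+t\bar E_t}{s_t},\ \frac{Z_t}{s_t}\Big)\Rightarrow(G,Z).$$
*The law of $(X_t-Z_t)/R_t$ under $Q_t$ converges to $\pi$ in total variation, in $\mathbb P$-probability.*

**Theorem 3 (spectrum).** *In (H), (M) and (S), let $\mathcal D$ be nonempty, bounded, open and convex. The sequence*
$$\big((\bar E_t-\lambda_k(s_t\mathcal D))/\gamma_t\big)_{k\ge1}$$
*converges in finite-dimensional distributions to the points, in decreasing order, of a Poisson process with intensity $|\mathcal D|e^{-\xi}d\xi$. In particular, as $L\to\infty$,*
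$$\frac{\lambda_2(L\mathcal D)-\lambda_1(L\mathcal D)}{\gamma_L}\Rightarrow \mathrm{Exp}(1).$$

As in [BK], the centering is a quantile, and we have no closed formula for it.

### Method

The probability of a low local eigenvalue is known only on a logarithmic scale. A Gumbel law needs ratios of such probabilities up to a factor $1+o(1)$. We obtain these ratios in three steps.

1. Dilation converts a change of energy into changes of the intensity and the obstacle size.
2. Convexity in $\log\nu$ turns the logarithmic asymptotics into an exact ratio limit for the change of intensity.
3. Near-equality in the Faber–Krahn inequality makes the change of obstacle size negligible.

Dilation of the cloud was used in [S23] to prove deconcentration. Our coarse graining is a simple form of the ideas in [DV, S98].

## 2. Low-energy states

### Conventions

Write $\mathcal E(\psi)=\int(\frac12|\nabla\psi|^2+V\psi^2)$, $B_L=B(0,L)$, and $\|\cdot\|$ for the $L^2$ norm. For a large parameter $R$, set
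$$\rho=R(\log R)^2,\qquad \ell=R^{10d},\qquad \delta=R^{-d-2-1/10}.$$
For $E>0$, set
$$J(E)=\nu v(\mu/E)^{d/2},\qquad E^+=E(1+R^{-1/8}).$$
An energy is *admissible* if it lies in $[A^{-1}R^{-2},AR^{-2}]$, where $A$ is any fixed constant. The constants $c,C$ may depend on $A$.

For $\sigma\in[\frac12,2]$, let $V^\sigma$ be built on the same points as $V$, with $a,\kappa,W$ replaced by $\sigma a,\ \sigma^{-2}\kappa,\ \sigma^{-2}W(\cdot/\sigma)$. Its principal eigenvalue is $\lambda^\sigma$. The estimates of this section hold for large $R$, uniformly over admissible energies, over the potentials $V^\sigma$, and over $\nu$ in compact subsets of $(0,\infty)$.

We use three standard facts.

**Localization formula.** If the $\chi_i$ are Lipschitz and $\sum\chi_i^2=1$, then
$$\mathcal E(\psi)=\sum_i\mathcal E(\chi_i\psi)-\tfrac12\int\sum_i|\nabla\chi_i|^2\psi^2 .$$
Averaging over translates of one cutoff shows that for $m\ge2\sqrt d$ there is $x\in\mathbb Z^d$ with
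$$\lambda(U\cap B(x,m))\le\lambda(U)+C_dm^{-2}. \tag{2.1}$$

**Ground states.** Ground states $\phi$ are taken nonnegative and normalized, and are extended by zero. For Lipschitz $\chi$,
$$\mathcal E(\chi\phi)=\lambda(U)\|\chi\phi\|^2+\tfrac12\int|\nabla\chi|^2\phi^2 . \tag{2.2}$$
Also $-\frac12\Delta\phi\le\lambda(U)\phi$ on $\mathbb R^d$. So if $\lambda(U)\le1$,
$$\sup_{B(x,b)}\phi^2\le C_b\int_{B(x,2b)}\phi^2. \tag{2.3}$$

**Faber–Krahn.** If $0\le g\in H^1(\mathbb R^d)$ and $0<|\{g>0\}|<\infty$, then
$$\tfrac12\|\nabla g\|^2\ge\mu\,(v/|\{g>0\}|)^{2/d}\|g\|^2 .$$
Equality holds only for multiples of translates and dilates of $\varphi$ (see [BZ]).

### Coarse graining

Tile space by cubic *cells* of fixed size, so small that every $V^\sigma$ is at least some $c>0$ on each cell containing a point of $\Pi$. Call such cells *occupied*. Group the cells into cubic *blocks* of $\lceil\sqrt R\rceil^d$ cells. A block is *sparse* if less than a fraction $R^{-1/4}$ of its cells are occupied.

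Let $\tilde\psi$ be the Fourier projection of $\psi$ onto the frequencies $|k|\le R^{-1/2}$.

**Lemma 1.** *Let $B$ be a ball of radius $\ell$, and let $S$ be the union of the sparse blocks meeting $B$.*

*(a) For $0\le w\le AR^d$, we have $\mathbb P(\nu|S|\ge w)\le\exp(-w+R^{d-1/6})$.*

*(b) Suppose $|S|\le AR^d$. Let $\psi\in H^1_0(B)$ satisfy $\|\psi\|=1$ and $\mathcal E(\psi)\le AR^{-2}$. For $g\in\{\psi,\tilde\psi\}$, put $\Omega_g=\{|g|>R^{-d/2-1/4}\}$. Then*
$$|\Omega_g\setminus S|\le CR^{d-1/4},\qquad \nu|\Omega_g|\ge(1-CR^{-1/4})\,J(\tfrac12\|\nabla g\|^2).$$

*Proof.* (a) Sum over the possible sets of occupied cells. A block $Q$ is sparse with probability at most
$$\exp\big(-\nu|Q|+C|Q|R^{-1/4}\log R\big)\le\exp\big(-(\nu-R^{-1/5})|Q|\big).$$
The event requires $n=\lceil w/(\nu|Q|)\rceil\le CR^{d/2}$ sparse blocks. They can be chosen in at most $(C\ell^d)^n$ ways, and distinct blocks are independent.

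(b) Let $Q$ be a non-sparse block, $O$ its occupied part, and $\bar\psi$ the mean of $\psi$ on $Q$. Then
$$|O|\bar\psi^2\le2\int_O\psi^2+2\int_Q(\psi-\bar\psi)^2 .$$
Poincaré's inequality now gives $\int_Q\psi^2\le CR^{5/4}\int_Q(|\nabla\psi|^2+V\psi^2)$. Also $\|\psi-\tilde\psi\|^2\le R\|\nabla\psi\|^2\le C/R$. Hence $\int_{S^c}g^2\le CR^{-3/4}$ for both choices of $g$. Chebyshev's inequality gives the first claim.

The function $(|g|-R^{-d/2-1/4})_+$ has norm at least
$$\|g\|_{L^2(S)}-R^{-d/2-1/4}|S|^{1/2}\ge1-CR^{-1/4}.$$
Faber–Krahn applied to it gives the second claim. ∎

Suppose $H^1_0(B)$ contains a bounded number of normalized functions $\psi_i$, with $\psi_i\psi_j=0$ for $i\ne j$ and $\mathcal E(\psi_i)\le E_i$ for admissible $E_i$. The sets $\Omega_{\psi_i}$ are disjoint, so
$$\nu|S|\ge\sum_iJ(E_i)-CR^{d-1/4}. \tag{2.4}$$
If $\nu|S|>\sum J(E_i)$ this is trivial, and otherwise Lemma 1(b) applies.

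It follows that for admissible $E$ and $\rho\le L\le\ell$,
$$\log\mathbb P(\lambda(B_L)\le E)=-J(E)+O(R^{d-1/6}). \tag{2.5}$$
The upper bound comes from (2.4) and Lemma 1(a). For the lower bound, leave the ball of radius $(\mu/E)^{1/2}+2a$ empty.

### Regular balls

Call a ball of radius $\ell$ *$E$-regular* if $\nu|S|\le J(E)+R^{d-1/8}$. By Lemma 1(a),
$$\mathbb P(B\text{ is not $E$-regular})\le\exp\big(-J(E)-\tfrac12R^{d-1/8}\big). \tag{2.6}$$
This is smaller than the probability in (2.5) by more than any power of $R$.

For $z\in\mathbb Z^d$, put $\Lambda(z)=\lambda(B(z,\rho))$. Call $z$ a *centre* if it minimizes $\Lambda$ over $\mathbb Z^d\cap B(z,3\rho)$, with ties broken lexicographically. Distinct centres are at distance at least $3\rho$.

**Lemma 2.** *Let $E$ be admissible and let $B=B(x_0,\ell)$ be $E$-regular.*

*(i) $\lambda_2(B)>2^{1/d}E$. Hence two disjoint open subsets of $B$ cannot both have principal eigenvalue at most $E^++\delta$.*

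*Now let $U\subset B(x_0,\ell/2)$ be open, with $\lambda(U)\le E^+$ and ground state $\phi$.*

*(ii) There is $x\in\mathbb Z^d$ within distance $CR$ of $U$ such that $\Lambda(x)\le\lambda(U)+\delta$ and $\int_{B(x,r)^c}\phi^2\le Ce^{-cr/R}$ for all $r>0$.*

*(iii) There is a centre $z$ within distance $3\rho$ of $U$ with $\Lambda(z)\le\lambda(U)+\delta$.*

*(iv) For each fixed $b$, we have $\int_{K_b}\phi^2\le C_bR^{-2-1/8}$.*

*(v) Put $r_E=(\mu/E)^{1/2}$ and $\bar x=\int y\,\phi(y)^2dy$. Then $\|r_E^{d/2}\phi(\bar x+r_E\,\cdot)-\varphi\|_{L^1}=o(1)$ as $R\to\infty$.*

*Proof.* (i) Take a second eigenfunction orthogonal to a ground state. If it changes sign, consider its positive and negative parts. If not, consider it together with the ground state. In both cases we get two functions with product zero and Rayleigh quotients at most $\lambda_2(B)$. Since $2J(2^{1/d}E)=\sqrt2J(E)$, the claim follows from (2.4) and regularity.

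(ii) By (2.1), choose $x$ with $\lambda(U\cap B(x,MR))\le E^++C(MR)^{-2}$. If $M$ is a large constant, (2.4) and regularity force
$$\lambda(U\setminus\bar B(x,MR))>3E .$$
Put $m(r)=\int_{B(x,r)^c}\phi^2$. For $r\ge MR$, apply (2.2) with a radial $\chi$ that rises linearly from $0$ at radius $r$ to $1$ at radius $r+E^{-1/2}$. This gives $m(r+E^{-1/2})\le\frac12m(r)$, and hence the exponential decay.

Now apply (2.2) with a cutoff that equals $1$ on $B(x,\rho-1)$ and vanishes outside $B(x,\rho)$. We get $\Lambda(x)\le\lambda(U)+Ce^{-c(\log R)^2}\le\lambda(U)+\delta$.

(iii) Let $z$ minimize $\Lambda$ over $\mathbb Z^d\cap B(x,6\rho)$, with the same tie rule. By (i), $|z-x|<2\rho$. So $z$ is a centre.

(iv) Lemma 1(b) for $g=\tilde\phi$, together with regularity, gives $\frac12\|\nabla\tilde\phi\|^2\ge E(1-CR^{-1/8})$. Subtract this from $\mathcal E(\phi)\le E^+$:
$$\tfrac12\|\nabla(\phi-\tilde\phi)\|^2+\int V\phi^2\le CR^{-2-1/8}. \tag{2.7}$$
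Let $g$ now be the projection of $\phi$ onto the frequencies $|k|\le1$. By Plancherel,
$$\begin{aligned}\|\phi-g\|^2+\|\nabla^2g\|^2&=\int\min(1,|k|^4)|\hat\phi|^2\\&\le R^{-1}\|\nabla\tilde\phi\|^2+\|\nabla(\phi-\tilde\phi)\|^2\le CR^{-2-1/8}.\end{aligned} \tag{2.8}$$
For a cell $Q$ with $b$-neighbourhood $Q'$,
$$\int_{Q'}g^2\le C_b\int_Qg^2+C_b\int_{Q'}|\nabla^2g|^2 .$$
To see this, approximate $g$ on $Q'$ by an affine function, using Poincaré's inequality twice. On affine functions the norms of $L^2(Q)$ and $L^2(Q')$ are equivalent.

Summing over occupied cells gives
$$\int_{K_b}\phi^2\le C_b\Big(\int V\phi^2+\|\phi-g\|^2+\|\nabla^2g\|^2\Big).$$
Now use (2.7) and (2.8).

(v) Take any sequence of instances with $R\to\infty$. The functions $r_E^{d/2}\phi(x+r_E\,\cdot)$ are bounded in $H^1$, and by (ii) they have uniform exponential tails. So a subsequence converges in $L^1\cap L^2$ to some $\psi\ge0$, and the barycentres of the squares converge. The limit satisfies $\|\psi\|=1$ and $\frac12\|\nabla\psi\|^2\le\mu$.

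By Lemma 1(b) and regularity, $|\Omega_\phi|\le(v+o(1))r_E^d$. Hence $|\{\psi>0\}|\le v$. The equality case of Faber–Krahn shows that $\psi$ is a translate of $\varphi$. ∎

## 3. The ratio limit

Define
$$q(E)=\mathbb P(0\text{ is a centre and }\Lambda(0)\le E),\qquad \gamma(E)=\frac{2E}{dJ(E)} .$$
For admissible $E$ we have $\gamma(E)\asymp R^{-d-2}$, so $\delta=o(\gamma(E))$.

**Proposition 3.** *As $R\to\infty$, uniformly over admissible $E$ and bounded $h$,*
$$\frac{q(E+h\gamma(E))}{q(E)}\to e^h,\qquad\log q(E)=-J(E)+O(R^{d-1/6}).$$

*Proof.* Put $L=R(\log R)^3$. Below, $L'=L(1+O(R^{-d}))$ and $\sigma=1+O(R^{-d})$.

**Step 1: counting centres.** We claim that
$$(1-o(1))|B_L|\,q(E)\le\mathbb P(\lambda(B_{L'})\le E)\le(1+o(1))|B_L|\,q(E+\delta). \tag{3.1}$$
A centre in $B_{L'-\rho}$ with $\Lambda\le E$ forces $\lambda(B_{L'})\le E$. If $B_\ell$ is $E$-regular, there is at most one such centre, by Lemma 2(i). Conversely, if $B_\ell$ is $E$-regular and $\lambda(B_{L'})\le E$, Lemma 2(iii) gives a centre in $B_{L'+4\rho}$ with $\Lambda\le E+\delta$.

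Take expectations and use $\rho=o(L)$. By (2.5) and (2.6), the irregular event is negligible even after multiplication by $L^d$. This proves (3.1). With (2.5), it also gives the estimate for $\log q$.

**Step 2: changing the intensity.** Let $\mathcal A=\{\lambda^\sigma(B_{L'})\le E\}$. Let $F(\theta)$ be its probability at intensity $\nu e^\theta$, and write $J=J(E)$ at intensity $\nu$. We claim that
$$\log F(\theta)-\log F(0)=-\theta J+o(1)\qquad\text{for }\theta=O(R^{-d}). \tag{3.2}$$
The event $\mathcal A$ depends only on the points in $B_{2L}$. Put $n=\nu|B_{2L}|$. The Poisson likelihood ratio gives
$$F(\theta)=e^{-n(e^\theta-1)}\,\mathbb E\big[e^{\theta\Pi(B_{2L})};\mathcal A\big].$$
Therefore
$$\Phi(\theta)=\log\frac{F(\theta)}{F(0)}+\theta J+n(e^\theta-1-\theta)$$
is convex, and $\Phi(0)=0$. By (2.5), for $|\theta|\le1$,
$$\Phi(\theta)=(n-J)(e^\theta-1-\theta)+O(R^{d-1/6}).$$
So $|\Phi(\pm\theta_0)|\le CL^dR^{-1/6}$ at $\theta_0=R^{-1/12}$. For $\theta=O(R^{-d})$, convexity gives
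$$|\Phi(\theta)|\le\frac{|\theta|}{\theta_0}\max_\pm|\Phi(\pm\theta_0)|\le C(\log R)^{3d}R^{-1/12}\to0 .$$
Since also $n\theta^2\to0$, (3.2) follows.

**Step 3: resizing the obstacles.** We claim that
$$\mathbb P(\lambda^\sigma(B_{L'})\le E+\delta)\ge(1-o(1))\,\mathbb P(\lambda(B_{L'})\le E), \tag{3.3}$$
and likewise with $\lambda$ and $\lambda^\sigma$ exchanged. The two proofs are the same.

Condition on the decreasing event $\{\lambda(B_{L'})\le E\}$. With conditional probability $1-o(1)$, the ball $B_\ell$ is $E$-regular and no cell meeting it holds more than $R^{1/100}$ points. The first assertion follows from (2.5) and (2.6). The second describes a decreasing event of probability $1-o(1)$, and decreasing events are positively correlated [LP, Theorem 20.4].

Let $\phi$ be a ground state in $B_{L'}$, and put $m_x=\sup_{B(x,3a)}\phi^2$. By (2.3) and Lemma 2(iv),
$$R^{-d}\sum_{x\in\Pi}m_x\le CR^{-d+1/100}\int_{K_{6a}}\phi^2=o(\delta). \tag{3.4}$$

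In (M) and (S), resizing changes each single obstacle by $O(R^{-d})$ in $L^1$. In (S) this uses the bounded variation of $W$. Thus $\int|V^\sigma-V|\phi^2\le CR^{-d}\sum m_x$, and $\phi$ is a suitable test function.

In (H), only an increase of the radius needs proof, say from $a'$ to $a''=a'+O(R^{-d})$. For $x\in\Pi$, consider the annulus $a'<|y-x|<3a$. Let $w$ solve $-\frac12\Delta w=1$ there, with boundary values $0$ on the inner sphere and $1$ on the outer one. The maximum principle gives
$$\phi(y)\le\sqrt{m_x}\,w(y)\le C\sqrt{m_x}\,(|y-x|-a').$$
Put $\chi=\min(1,R^d\operatorname{dist}(\cdot,K_{a''}))$. Its gradient is supported in shells of volume $O(R^{-d})$ around the points $x\in\Pi$. On the shell around $x$, $\phi^2\le Cm_xR^{-2d}$. Hence
$$\int|\nabla\chi|^2\phi^2\le CR^{-d}\sum m_x .$$
Also $\|\chi\phi\|^2\ge\frac12$ by Lemma 2(iv). By (2.2) and (3.4), $\chi\phi$ is a suitable test function. This proves (3.3).

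**Step 4: dilation.** Write $E'=E+h\gamma(E)=\sigma^2E$. Then $\sigma^{-d}=e^\theta$ with $\theta=-h/J+O(J^{-2})$. Dilating space by $\sigma$ and using (3.2),
$$\begin{aligned}\mathbb P_\nu(\lambda(B_L)\le E')&=\mathbb P_{\nu\sigma^{-d}}(\lambda^\sigma(B_{\sigma L})\le E)\\&=(e^h+o(1))\,\mathbb P_\nu(\lambda^\sigma(B_{\sigma L})\le E).\end{aligned}$$
By (3.1) and (3.3),
$$q(E')\le(e^h+o(1))\,q(E+2\delta),\qquad q(E'+\delta)\ge(e^h-o(1))\,q(E-\delta).$$
These bounds are uniform in $E$ and $h$. Apply the first at $E-2\delta$ and the second at $E+\delta$. Since $\delta=o(\gamma(E))$, adjusting $h$ by $o(1)$ gives the ratio limit. ∎

## 4. The Poisson limit and Theorem 3

From now on $R=R_t$, $E=E_t$, $\gamma=\gamma_t$ and $s=s_t$. Then $J(E)=d\log t$ and $\gamma(E)=\gamma$. Define
$$\bar E=\bar E_t=\inf\{E':q(E')\ge s^{-d}\}.$$
Since $\log s=\log t-O(\log R)$, Proposition 3 gives $\bar E=E(1+O(R^{-1/6}))$. In particular $(E^+-\bar E)/\gamma\to\infty$.

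For every $\varepsilon>0$ we have $q(\bar E-\varepsilon\gamma)<s^{-d}\le q(\bar E+\varepsilon\gamma)$. The ratio limit therefore gives
$$s^dq(\bar E-\xi\gamma)\to e^{-\xi}\qquad(\xi\in\mathbb R). \tag{4.1}$$
For $E'\in[E/2,\bar E]$ we have $\gamma(E')\le(1+o(1))\gamma$, so $q(E'-\gamma)\le e^{-1/2}q(E')$. Iterating,
$$s^dq(\bar E-\xi\gamma)\le Ce^{-\xi/2}\qquad\text{if }\xi\ge0\text{ and }\bar E-\xi\gamma\ge E/2. \tag{4.2}$$

Let $\mathcal G_t$ be the event that $B(x,\ell)$ is $E$-regular for all $x\in\mathbb Z^d\cap B_{2t}$. In (M) and (S), require also that $V\le\log t$ on $B_{3t}$. By (2.6) and Poisson tail bounds, $\mathbb P(\mathcal G_t)\to1$. On $\mathcal G_t$, (2.4) shows that $\Lambda>E/2$ throughout $\mathbb Z^d\cap B_{2t}$.

Put $\xi(z)=(\bar E-\Lambda(z))/\gamma$.

**Proposition 4.** *The points $(z/s,\xi(z))$, with $z$ ranging over centres, converge in law on $\mathbb R^d\times(-\infty,\infty]$ to a Poisson process with intensity $dz\,e^{-\xi}d\xi$.*

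*Proof.* The number of points in a relatively compact finite union of rectangles is a sum of $O(s^d)$ indicators $I_z$. Its mean converges to the stated intensity by (4.1). Each $I_z$ is independent of the family of indicators at distance more than $10\rho$.

By the Chen–Stein bound [AGG, Theorem 1], the total variation distance to a Poisson law is at most
$$C\sum_{|z-z'|\le10\rho}\big(\mathbb EI_z\,\mathbb EI_{z'}+1_{z\ne z'}\,\mathbb EI_zI_{z'}\big).$$
Distinct centres are at least $3\rho$ apart, and values of $\Lambda$ at that distance are independent. So each term is at most $2\,\mathbb P(\Lambda(0)\le E^+)^2=t^{-2d+o(1)}$, by (2.5). The sum tends to zero. Means and void probabilities thus converge, which suffices by Kallenberg's criterion. ∎

Let $\Lambda_k(U)$ be the $k$th smallest value of $\Lambda$ among the centres within distance $3\rho$ of $U$. It is $\infty$ if there are fewer than $k$ of them.

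**Lemma 5.** *On $\mathcal G_t$, for every open $U\subset B_t$ and every $k$,*
$$\lambda_k(U)\ge\min(\Lambda_k(U),E^+)-3\delta .$$

*Proof.* For $k=1$, apply (2.1) with $m=\ell/2$, and then Lemma 2(iii). Since $\ell^{-2}=o(\delta)$, this gives the bound with $2\delta$ in place of $3\delta$.

In general, put $M=\min(\Lambda_k(U),E^+)$. Let $z_1,\dots,z_j$ be the centres within $3\rho$ of $U$ that have $\Lambda<M$, so $j<k$. By Lemma 2(i) they are at least $\ell/2$ apart.

Choose $\chi_0^2+\dots+\chi_j^2=1$ with $\sum|\nabla\chi_i|^2\le C\ell^{-2}$. For $i\ge1$, take $\chi_i$ equal to $1$ on $B(z_i,\ell/8)$ and supported in $B(z_i,\ell/4)$. Let $\psi\in H^1_0(U)$ satisfy the $j$ linear conditions that $\chi_i\psi$ is orthogonal to the ground state of $B(z_i,\ell)$.

Lemma 2(i) gives $\mathcal E(\chi_i\psi)\ge M\|\chi_i\psi\|^2$ for $i\ge1$. The case $k=1$, applied to $U\setminus\bigcup_i\bar B(z_i,\ell/8)$, gives $\mathcal E(\chi_0\psi)\ge(M-2\delta)\|\chi_0\psi\|^2$. The localization formula and the min–max principle finish the proof. ∎

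*Proof of Theorem 3.* Fix $k$ and a large $A$. By (4.1), with probability tending to one, no centre with $\xi\ge-A$ lies within $3\rho$ of the boundary of $s\mathcal D$. By Proposition 4, with probability close to one, at least $k$ such centres lie in $s\mathcal D$.

Their balls $B(z,\rho)$ are disjoint, so $\lambda_i(s\mathcal D)\le\Lambda_i(s\mathcal D)$ for $i\le k$. Lemma 5 gives the reverse inequality up to $3\delta=o(\gamma)$. The convergence follows from Proposition 4.

The top gap of the limiting process is $\mathrm{Exp}(1)$. Finally, every large $L$ equals $s_t$ for some $t$, and $\gamma_{s_t}\sim\gamma_t$. ∎

## 5. The cost of travel

From here on the model is (M) or (S). Let $\tau_y$ be the hitting time of $\bar B(y,1)$, and put
$$h_y(x)=\mathbf E_x\Big[\exp\Big(-\int_0^{\tau_y}V(X_r)dr\Big);\ \tau_y<\infty\Big].$$
The shape theorem gives a deterministic norm $\alpha$ such that almost surely, as $|y|\to\infty$,
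$$-\log h_y(0)=\alpha(y)+o(|y|),\qquad-\log h_0(y)=\alpha(y)+o(|y|). \tag{5.1}$$
For (S), see [S98, Section 5.2]. For (M), [BL, Theorem 2.2 and Lemmas 2.3–2.4] give (5.1) with a seminorm.

That seminorm is a norm, for the following reason. Consider the first hitting points of the spheres of radii $2a,4a,\dots$ about $0$. Independently for each sphere, with a fixed positive probability, a Poisson point lies within $a/2$ of the hitting point. In that case $V=\kappa$ until the path has moved a distance $a/2$. Hence $\mathbb Eh_y(0)\le Ce^{-c|y|}$.

Let $P^U_r$ be the Dirichlet semigroup of $H$ in $U$, with kernel $p_U$. Put $\lambda'(U)=\min(\lambda(U),2E)$. The next bound charges the full eigenvalue and almost the full travel cost at once.

**Proposition 6.** *Fix $\varepsilon\in(0,1)$. For large $t$, on $\mathcal G_t$, for all open $U\subset B_t$, all $y\in B_t$ and all $r\ge2$,*
$$p_U(r,0,y)\le\exp\big(-r(\lambda'(U)-\delta)+\ell\big)\,\big(h_y(0)h_0(y)\big)^{(1-\varepsilon)/2}.$$

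*Proof.* We use the Agmon–Davies method of exponential weights [Da]. The weight is built from two supersolutions, as in [DFP], and is then flattened near the clearings.

**A Hardy inequality.** Each $h\in\{h_0,h_y\}$ is positive, locally Lipschitz, and satisfies $Hh\ge0$ weakly. Testing against $\psi^2/h$ gives
$$\mathcal E(\psi)\ge\tfrac12\int|\nabla\psi-\psi\nabla\log h|^2 .$$
Put $f=\frac12\log(h_y/h_0)$. Averaging the two inequalities yields
$$\mathcal E(\psi)\ge\tfrac12\int|\nabla f|^2\psi^2. \tag{5.2}$$
Since $V\le\log t=CR^d$, we also have
$$|f(w)-f(w')|\le CR^d(1+|w-w'|)\qquad\text{on }B_{2t}. \tag{5.3}$$
Indeed, Harnack's inequality applies to $h$ away from its target ball, and $e^{-CR^d}\le h\le1$ within a fixed distance of that ball.

**Bad sites.** Call $x\in\mathbb Z^d\cap B_{3t/2}$ *bad* if $\lambda(B(x,R))\le AR^{-2}$. Let $U_0$ be the part of $B_t$ at distance more than $R$ from all bad sites. By (2.1), $\lambda(U_0)\ge(A-C_d)R^{-2}$. Fix $A$ so large that
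$$\varepsilon\lambda(U_0)\ge2E. \tag{5.4}$$
By (2.4), a regular ball contains boundedly many disjoint balls $B(x,R)$ with $x$ bad. So any ball of radius $\ell/2$ contains at most $CR^d$ bad sites.

**Flattening.** Let $\vartheta:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. Define
$$\zeta(w,\theta)=1-\prod_{x\text{ bad}}\Big[1-\vartheta\Big(\frac{4|w-x|}{\ell}\Big)\vartheta\Big(\frac{\theta-f(x)}{R^{2d+3}}\Big)\Big],$$
$$g(w)=(1-\varepsilon)\Big(f(w)-\int_{-\infty}^{f(w)}\zeta(w,\theta)\,d\theta\Big).$$
The count of bad sites gives $\int\zeta\,d\theta\le CR^{3d+3}$ and $\int|\nabla_w\zeta|\,d\theta\le CR^{3d+3}/\ell$. Therefore
$$\begin{aligned}g&=(1-\varepsilon)f+O(R^{3d+3}),\\ \nabla g&=(1-\varepsilon)\big(1-\zeta(w,f(w))\big)\nabla f+O(R^{3-7d}).\end{aligned} \tag{5.5}$$
By (5.3), $\zeta(w,f(w))=1$ within distance $2R^{d+2}$ of a bad site.

Choose $\chi_0^2+\chi_1^2=1$ with gradients $O(R^{-d-2})$. Take $\chi_0=0$ within distance $R^{d+2}$ of the bad sites, and $\chi_0=1$ beyond distance $2R^{d+2}$. By (5.5) and convexity of the square,
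$$|\nabla g|^2\le(1-\varepsilon)\chi_0^2|\nabla f|^2+o(\delta).$$
For $\psi\in H_0^1(U)$ we have $\mathcal E(\chi_1\psi)\ge\lambda(U)\|\chi_1\psi\|^2$. By (5.2) and (5.4),
$$\mathcal E(\chi_0\psi)\ge\frac{1-\varepsilon}2\int|\nabla f|^2\chi_0^2\psi^2+2E\|\chi_0\psi\|^2 .$$
The localization formula now gives
$$\mathcal E(\psi)-\tfrac12\int|\nabla g|^2\psi^2\ge(\lambda'(U)-\delta)\|\psi\|^2. \tag{5.6}$$

**The kernel bound.** For $\psi_r=e^gP^U_r\psi$,
$$\frac{d}{dr}\|\psi_r\|^2=-2\mathcal E(\psi_r)+\int|\nabla g|^2\psi_r^2 .$$
By (5.6), $\|e^gP^U_re^{-g}\|_{2\to2}\le e^{-r(\lambda'(U)-\delta)}$. Hence
$$p_U(r,0,y)\le e^{-(r-2)(\lambda'(U)-\delta)}\,\|e^gp_U(1,0,\cdot)\|\,\|e^{-g}p_U(1,y,\cdot)\| .$$
Bound $p_U(1,\cdot,\cdot)$ by the Gaussian kernel and use (5.3) and (5.5). The product of the two norms is at most
$$\exp\big((1-\varepsilon)(f(0)-f(y))+CR^{3d+3}\big).$$
Since $f(0)-f(y)=\frac12\log(h_y(0)h_0(y))$ and $R^{3d+3}=o(\ell)$, the claim follows. ∎

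We also need an elementary bound. For $U\subset B_t$, $r\ge0$ and $0\le\lambda\le1$,
$$\|P_r^UF\|_\infty\le Ct^{d/2}e^{-\lambda r}\|F\|_\infty. \tag{5.7}$$
This holds if $\lambda\le\lambda_1(U)$. It also holds if $\lambda\le\lambda_2(U)$ and $F$ is orthogonal to the ground state of $U$. For $r\le1$ it is trivial. For $r>1$ use the spectral theorem and $\|P_1^U\|_{2\to\infty}\le C$.

The *weight* of a set of paths on $[0,T]$ is the $\mathbf E_0$-expectation of $\exp(-\int_0^TV(X_r)dr)$ on that set. From now on, $o(\cdot)$ may depend on the environment through (5.1).

**Corollary 7.** *Fix $\varepsilon\in(0,\frac12)$. On $\mathcal G_t$, uniformly in $U\subset B_t$, $T\le t$ and $b\ge0$, the paths on $[0,T]$ that stay in $U$ and reach $\{\alpha\ge bs\}$ have weight at most*
$$\exp\big(-T\lambda'(U)-(1-2\varepsilon)bs+o(s)\big)+e^{-t}.$$

*Proof.* If $bs\le t^{3/4}$, use (5.7). Otherwise, discard the paths that oscillate by more than $t^{2/3}$ on some interval $[n,n+1]$ with $n\le t$. They have probability at most $e^{-t}$.

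Each remaining path has $\alpha(X_n)\ge(1-o(1))bs$ at some integer $n\in[2,T]$. Apply Proposition 6 and (5.1) on $[0,n]$, and (5.7) on $[n,T]$. Then sum over $n$ and integrate over $X_n\in B_t$. The errors $t\delta$, $\ell$ and $O(\log t)$ are all $o(s)$. ∎

## 6. Proof of Theorem 2

### The optimal centre

Let $z_*$ maximize
$$\Psi(z)=\xi(z)-\alpha(z)/s$$
over the centres in $B_{2t}$. Break ties lexicographically, and put $z_*=0$ if there is no centre. Write $\Psi_*=\Psi(z_*)$, $\Lambda_*=\Lambda(z_*)$, $\alpha_*=\alpha(z_*)$, and
$$\mathfrak m=-t\Lambda_*-\alpha_*=-t\bar E+s\Psi_* .$$
Let $\phi_0$ be the ground state of $B(z_*,\ell/2)$, and define
$$Z_t=\int y\,\phi_0(y)^2dy .$$
Then $|Z_t-z_*|\le\ell=o(s)$.

Consider the following properties, for constants $A\ge1$ and $\eta\in(0,1)$.

* **(a)** $\mathcal G_t$ holds, and every centre in $B_{2t}$ satisfies $\xi(z)\le\min\big(A+\alpha(z)/(4s),\,R^{1/4}\big)$.
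* **(b)** $\Psi_*\ge-A$.
* **(c)** Every other centre in $B_{2t}$ satisfies $\Psi(z)\le\Psi_*-3\eta$.

By (4.2), and because $\Lambda>E/2$ on $\mathcal G_t$, property (a) fails with probability at most
$$o(1)+C\sum_{k\ge0}(k+1)^de^{-A/2-k/8}+C\gamma^{-d}e^{-R^{1/4}/2}\le Ce^{-A/2}+o(1).$$
Under (a), every centre with $\Psi\ge-A$ has $\alpha(z)\le3As$ and $-A\le\xi(z)\le2A$. So Proposition 4 determines the joint limit of the largest values of $\Psi$ and their locations.

The map $(z,\xi)\mapsto(z,x)=(z,\xi-\alpha(z))$ sends the limiting intensity to $e^{-\alpha(z)}dz\,e^{-x}dx$. Hence
$$(\Psi_*,Z_t/s)\Rightarrow(G,Z). \tag{6.1}$$
The limiting maximum is unique. So, for $A$ large and then $\eta$ small, (a)–(c) hold with probability as close to one as we like for all large $t$. We assume them from now on, and fix any
$$0<\varepsilon\le\frac{\eta}{64(A+1)} .$$

Put
$$D=\{\alpha<\alpha_*+\eta s\},\qquad B_*=\bar B(z_*,4\rho),\qquad D'=D\setminus B_* .$$
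By (c), any centre $z\ne z_*$ within $3\rho$ of $D$ has $\xi(z)\le\xi(z_*)-2\eta+o(1)$. Lemma 5 gives
$$\lambda(D)\ge\Lambda_*-3\delta,\qquad\min\big(\lambda_2(D),\lambda(D')\big)\ge\Lambda_*+\eta\gamma. \tag{6.2}$$

### Lower bound

For $y\in\bar B(z_*,1)$ and $w\in B(z_*,\rho)$, the heat kernel of $H$ from $y$ to $w$ at time $1$ is at least $\exp(-C\rho^2-\log t)$. By (2.3), the ground state of $B(z_*,\rho)$ is bounded by a constant, so its integral is at least $c$. The spectral theorem then gives
$$u_t(y)\ge u_{t+1}(y)\ge e^{-t\Lambda_*-\ell}.$$
By the strong Markov property and $V\ge0$,
$$u_t(x)\ge h_{z_*}(x)\,e^{-t\Lambda_*-\ell}\qquad\text{for all }x. \tag{6.3}$$
In particular $u_t\ge e^{\mathfrak m-o(s)}$.

### Negligible paths

Call a path on $[0,t]$ *good* if it stays in $D$ and hits $B_*$ by time $t/2$. We claim that
$$\text{the paths that are not good have weight at most }e^{\mathfrak m-\eta s/4}. \tag{6.4}$$
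Since $\mathfrak m=-o(t)$, we may ignore polynomially many terms of size $e^{-ct}$. These include the paths that leave $B_t$ and those with the large oscillations discarded in Corollary 7. Three classes remain.

*Paths that leave $D$.* Sort them according to
$$\sup_{r\le t}\alpha(X_r)\in[bs,(b+\varepsilon)s),\qquad b\in\alpha_*/s+\eta+\varepsilon\mathbb N_0 .$$
Such a path stays in $U_b=\{\alpha<(b+\varepsilon)s\}\cap B_t$. Let $z$ maximize $\xi$ among the centres within $3\rho$ of $U_b$. Then $\alpha(z)\le(b+2\varepsilon)s$ and $\Lambda(z)\le\Lambda_*\le E^+$. By Lemma 5 and Corollary 7, the weight is at most
$$\exp\big(-t\bar E+s[\xi(z)-(1-2\varepsilon)b]+o(s)\big).$$
If $b\ge4A+4$, then (a) and (b) bound the bracket by $A+1-b/2\le\Psi_*-1$.

For smaller $b$ we use $\xi(z)-b\le\Psi_*-\eta$. If $z=z_*$, this follows from $b\ge\alpha_*/s+\eta$. Otherwise it follows from (c). So the bracket is at most $\Psi_*-7\eta/8$ in all cases. There are only polynomially many values of $b$.

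*Paths that stay in $D'$.* Repeat the argument with $U_b\cap D'$, for $b\in\varepsilon\mathbb N_0$ and $b\le3A+1$. Now $z\ne z_*$, so (c) gives the same bound. If no relevant centre has $\Lambda\le E^+$, the bound is better still, because $(E^+-\bar E)/\gamma\to\infty$.

*Paths that stay in $D$ and first hit $B_*$ after time $t/2$.* Suppose the hit occurs in $(n,n+1]$, so $n\ge t/2-1$. The path stays in $D'$ until time $n$, and $\alpha(X_n)\ge\alpha_*-o(s)$. By Corollary 7, (5.7) and (6.2), the weight is at most
$$\exp\big(-n(\Lambda_*+\eta\gamma)-(1-2\varepsilon)\alpha_*-(t-n)\Lambda_*+o(s)\big)\le e^{\mathfrak m-3\eta s/8+o(s)} .$$
Summing over $n$ completes the proof of (6.4).

### Good paths

By Corollary 7 and (6.2), the paths on $[0,t/2]$ that stay in $D$ and hit $B_*$ have weight at most
$$\exp\big(-t\Lambda_*/2-(1-2\varepsilon)\alpha_*+o(s)\big). \tag{6.5}$$
Apply (5.7) on $[t/2,t]$ and add (6.4). This gives $\log u_t\le\mathfrak m+6A\varepsilon s+o(s)$. Since $\varepsilon$ can be arbitrarily small,
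$$\log u_t=\mathfrak m+o(s). \tag{6.6}$$
With (6.1), this proves the first assertion of Theorem 2.

Let $\phi$ be the ground state of $D$, and put $\pi_t(dy)=\phi(y)dy/\int\phi$. For a Borel set $\Gamma$, define
$$F=1_{Z_t+R\Gamma}-\pi_t(Z_t+R\Gamma). \tag{6.7}$$
Then $|F|\le1$ and $F$ is orthogonal to $\phi$. So (5.7) holds in $D$ with $\lambda=\Lambda_*+\eta\gamma$. Together with (6.4) and (6.5), this gives
$$\Big|\int F(X_t)\,dQ_t\Big|\le2e^{\mathfrak m-\eta s/4}/u_t\to0,$$
uniformly in $\Gamma$.

It remains to identify $\pi_t$. Apply Lemma 2(ii) to $\phi_0$. By Lemma 2(i), the resulting point $x$ is within $2\rho$ of $z_*$.

Take a smooth cutoff $\chi$ equal to $1$ on $B(z_*,\ell/4)$ and supported in $B(z_*,\ell/3)$. The decay in Lemma 2(ii), with (2.2) to control the gradient, gives
$$\|(1-\chi)\phi_0\|+\|(H-\lambda_0)(\chi\phi_0)\|\le Ce^{-c\ell/R},$$
where $\lambda_0=\lambda(B(z_*,\ell/2))\le\Lambda_*$. By the gap in (6.2) and positivity,
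$$\|\phi-\phi_0\|\le C(\eta\gamma)^{-1}e^{-c\ell/R}.$$
Since $\ell/R\gg\log t$, also $\|\phi-\phi_0\|_{L^1}\to0$. Lemma 2(v), with $r_E=R$, now yields
$$\sup_\Gamma|\pi_t(Z_t+R\Gamma)-\pi(\Gamma)|\to0. \tag{6.8}$$
Theorem 2 follows. ∎

## 7. Proof of Theorem 1

We work in (M), under (a)–(c). The branching rate is $\beta-V\in[0,\beta]$. By the many-to-one formula, the expected number of particles at time $T$ whose ancestral paths lie in a given set is $e^{\beta T}$ times the weight of that set.

Start a BBM at $y$ and kill particles when they leave $U\subset B_t$. Let $Y_r^U(F)$ be the sum of $F$ over the particles at time $r$. The standard second moment formula is
$$\mathsf E_y^\omega[Y_r^U(F)^2]=e^{\beta r}P_r^U(F^2)(y)+2\int_0^re^{\beta\theta}P_\theta^U\Big[(\beta-V)\big(e^{\beta(r-\theta)}P_{r-\theta}^UF\big)^2\Big](y)\,d\theta .$$
So if $|F|\le1$ and (5.7) holds with some $\lambda\le\beta/4$, then
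$$\mathsf E_y^\omega[Y_r^U(F)^2]\le Ct^de^{2(\beta-\lambda)r}. \tag{7.1}$$

### Population size

Markov's inequality and (6.6) give $\log N_t\le\beta t+\mathfrak m+o(s)$, with quenched probability tending to one.

For the lower bound, we first let the population grow near the origin until time $T=sR^{1/2}=o(t)$. By (1.1), with probability tending to one,
$$N_T\ge\exp(\beta T-CsR^{-3/2}).$$
The expected number of particles outside $B(0,sR^{-1/4})$ at time $T$ is at most $C\exp(\beta T-cs/R)$, by a Gaussian tail bound. This is negligible in comparison. So, with probability tending to one, that ball holds $n\ge e^{\beta T-o(s)}$ particles at time $T$.

Condition on the process up to time $T$. For the $i$th of these particles, at position $y_i$, let $Y_i$ count its descendants at time $t$ whose paths stay in $B_t$ after time $T$. The $Y_i$ are independent.

Since $V\le\kappa$, Harnack's inequality gives $h_{z_*}(y_i)\ge e^{-C(1+|y_i|)}h_{z_*}(0)$. As $|y_i|=o(s)$, (6.3) yields
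$$\mathsf E^\omega Y_i\ge e^{\beta(t-T)}\big(u_t(y_i)-Ce^{-ct}\big)\ge e^{\beta(t-T)+\mathfrak m-o(s)}=:M,$$
uniformly in $i$.

By (a) and Lemma 5, $\lambda(B_t)\ge\bar E-2R^{1/4}\gamma$. Also $\mathfrak m\ge-t\bar E-As$ and $T\bar E=o(s)$. So (7.1) gives
$$\mathsf E^\omega Y_i^2\le M^2e^{5sR^{1/4}} .$$
By Chebyshev's inequality, $\sum Y_i<nM/2$ has probability at most $4e^{5sR^{1/4}}/n$. This tends to zero, since $\log n\ge(\beta-o(1))sR^{1/2}$.

Hence, with quenched probability tending to one,
$$\log N_t=\beta t+\mathfrak m+o(s). \tag{7.2}$$
With (6.1) and (6.6), this proves the assertions about $\log N_t$.

### Location of the particles

Take $F$ as in (6.7), and let $\Sigma$ be the sum of $F$ over all particles at time $t$. By (6.4), the particles whose paths are not good contribute at most $e^{\beta t+\mathfrak m-\eta s/4}$ to $\mathsf E^\omega|\Sigma|$.

Group the other particles by their ancestor at time $t/2$. Each ancestor that has stayed in $D$ and hit $B_*$ contributes a copy of $Y^D_{t/2}(F)$. By (6.2) and (7.1), its conditional absolute mean is at most
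$$Ct^{d/2}e^{(\beta-\Lambda_*-\eta\gamma)t/2}.$$
The expected number of such ancestors is at most $e^{\beta t/2}$ times (6.5). Altogether,
$$\mathsf E^\omega|\Sigma|\le2e^{\beta t+\mathfrak m-\eta s/4}.$$
Markov's inequality and (7.2) show that $\Sigma/N_t\to0$ in probability. By (6.7) and (6.8), the fraction of the particles in $Z_t+R_t\Gamma$ therefore tends to $\pi(\Gamma)$.

Since (a)–(c) hold with probability arbitrarily close to one, Theorem 1 follows. ∎
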